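\documentclass{amsart}

\usepackage[centertags]{amsmath}
\usepackage{amssymb,amsthm}
\usepackage{hyperref}

\title{Unstable models for Waldhausen $K$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\hAut}{hAut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\cross}{cr}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator*{\holim}{holim}
\newcommand{\op}{^{\mathrm{op}}}
\newcommand{\cob}{\operatorname{\mathsf{Cob}}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
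\newcommand{\bD}{\mathbf D}
\newcommand{\bL}{\mathbf L}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\Ks}{K^{\sqcup}}
\newcommand{\Cst}{C^{\mathrm{st}}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}

\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{\textup{(}\theenumi\textup{)}}

\begin{document}

\begin{abstract}
We prove that the group completion of a category of free objects is unchanged by stabilization, provided that the Goodwillie tower of the identity has connective layers on these objects and converges strongly. As a first example, we show that for every $n\geq 2$ the homotopy automorphisms of wedges of $n$-spheres have the stable homology of Waldhausen's $A(*)$, and that the cobordism category of $2$-dimensional complexes is a model for $A$-theory. As a second example, we identify the integral stable homology of the automorphism groups of free nilpotent groups. The plus constructions of these discrete groups converge to the unit component of $A(*)$ as the nilpotency class grows.
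\end{abstract}

\maketitle

\section{Introduction}

Algebraic $K$-theory has two kinds of definitions. One starts from the automorphism groups of free objects and applies group completion, or the plus construction. The other starts from cofibre sequences and applies Waldhausen's $S_\bullet$-construction \cite{Wa} or, equivalently, the cobordism category of Raptis and Steimle \cite{RS}. For modules over a ring the two agree, which is why $K$-theory computes the stable homology of general linear groups. For spaces, Waldhausen compared them after a passage to the limit over suspensions. In the case of a point, his theorem reads
\[
A(*)\simeq \Z\times \colim_{n}\ B\hAut_*\Big(\bigvee\nolimits^{\infty}S^n\Big)^+ .
\]
The terms $n=0$ and $n=1$ of this colimit are both equivalent to $Q_0S^0$, by the theorems of Barratt--Priddy--Quillen \cite{BP} and Galatius \cite{Ga}. For fixed $n\geq 2$, the Freudenthal theorem identifies the $n$-th term only in degrees up to about $n$.

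Our main result (Theorem \ref{main}) gives a general condition under which no suspensions are needed. Let $T$ be a compact object of a pointed compactly generated $\infty$-category, and let $R$ be the endomorphism ring spectrum of $\Sigma^\infty T$. Suppose that the Goodwillie tower of the identity converges on finite coproducts of copies of $T$, and that its layers there are connective, with connectivity tending to infinity (Definition \ref{def-convergent}). We prove that
\[
B\Aut(T^{\sqcup\infty})^+\longrightarrow B\GL_\infty(R)^+
\]
is a weak homotopy equivalence. This holds integrally and in all degrees, although $\Aut(T^{\sqcup r})\to\GL_r(R)$ is usually far from being an equivalence.

The first application (Theorem \ref{spheres}) is that Waldhausen's colimit is attained at $n=2$. For every connected space $X$ and every $n\geq 2$,
\[
A(X)\simeq \Z\times B\hAut_X\Big(X\vee\bigvee\nolimits^\infty S^n\Big)^+ .
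\]
For $X=*$, this settles all the cases left open by \cite{BP} and \cite{Ga}. We also show that, in the cobordism model for $A(X)$ of \cite{RS}, it is enough to use formal cobordisms of dimension at most $2$.

The second application concerns discrete groups. Let $N^c_r$ be the free nilpotent group of class $c$ and rank $r$. Szymik proved that the groups $\Aut(N_r^c)$ satisfy homological stability \cite{Sz1} and have the rational stable homology of $\GL_r(\Z)$ \cite{Sz2}. Bohmann and Szymik \cite{BS} studied the resulting tower of $K$-theories, which lies between the sphere spectrum and $K(\Z)$. We identify each stage of this tower with the $K$-theory of a ring spectrum, namely a stage of Curtis's lower central series tower of the sphere spectrum. It follows that
\[
A(*)\simeq \Z\times \holim_c\ B\Aut(N^c_\infty)^+
\]
(Theorem \ref{nilpotent}). Together with \cite{Ga} and \cite{WJR}, this describes the stable space of smooth $h$-cobordisms on a disc in terms of group theory alone: it is the homotopy fibre of the map which compares free groups with their nilpotent quotients (Corollary \ref{hcob}). The corresponding tower of automorphism groups of finite $p$-groups converges $p$-adically to $\Omega^\infty_0(\Sph\vee\Sigma\mathbb{CP}^\infty_{-1})$ (Theorem \ref{pgroups}).

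The proof is an integral form of a familiar rational argument, in which invariant theory removes the contribution of a nilpotent kernel to stable homology (see \cite{Sz2, BM}). Integrally, the individual homology groups of the kernel do contribute. We therefore filter by Heuts's Goodwillie tower of $\infty$-categories \cite{He}, and not by Postnikov sections or by a central series. All correction terms are then homotopy colimits of multiadditive functors with more covariant than contravariant variables, and such functors have no stable homology. Over discrete rings this vanishing is a known consequence of theorems of Scorichenko and Pirashvili (see \cite{Dj}). We give a short proof for all additive $\infty$-categories, using an induction modelled on one of Quillen's \cite{Qu2}.

\medskip

Section \ref{sec-additive} proves the vanishing theorem. Section \ref{sec-comparison} recalls what we need from Goodwillie calculus and proves the main result. Sections \ref{sec-spaces} and \ref{sec-groups} treat retractive spaces and nilpotent groups, respectively. We use the language of $\infty$-categories, so limits and colimits are homotopy invariant throughout.

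\section{The stable homology of an additive category}\label{sec-additive}

\subsection{Coefficient systems}
By a \emph{theory} we mean an essentially small $\infty$-category $\cB$ with a zero object and finite coproducts, together with an object $T$ such that for every $W\in\cB$ there are $W'\in\cB$ and $r\geq0$ with $W\sqcup W'\simeq T^{\sqcup r}$. The maximal subgroupoid $\cB^\simeq$ is an $E_\infty$-monoid under coproduct. We write $\Ks(\cB)$ for its group completion and $s$ for the endomorphism $-\sqcup T$ of $\cB^\simeq$.

By the group completion theorem \cite{MS, RW}, the homology of $\Ks(\cB)$ is that of the mapping telescope of $s$. Its unit component is the plus construction of $B\Aut(T^{\sqcup\infty})=\colim_r B\Aut(T^{\sqcup r})$.

Fix a prime field $k$, and let $D(k)_{\geq0}$ be the connective part of its derived $\infty$-category.

\begin{defn}
A \emph{coefficient system} on $\cB$ is a functor $M\colon\cB^\simeq\to D(k)_{\geq0}$ together with a natural transformation $M\to M\circ s$. This transformation induces an endomorphism $\sigma$ of $\colim_{\cB^\simeq}M$, and we put
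\[
\Cst(\cB;M)=\colim\Big(\colim_{\cB^\simeq}M\xrightarrow{\ \sigma\ }\colim_{\cB^\simeq}M\xrightarrow{\ \sigma\ }\cdots\Big).
\]
\end{defn}

For the constant system, $\Cst(\cB;k)$ computes $H_*(\Ks(\cB);k)$. Colimits, tensor products and connectivity of coefficient systems are understood objectwise. The functor $\Cst(\cB;-)$ preserves colimits and takes values in $D(k)_{\geq0}$, so it preserves cofibre sequences and $N$-connected maps. Coefficient systems can be pulled back along functors which preserve finite coproducts and the object $T$. We omit such pullbacks from the notation.

\subsection{Tensor systems}
For the rest of this section, $\cA$ is a theory which is a full additive subcategory of a stable $\infty$-category. Let
\[
L\colon(\cA\op)^q\times\cA^p\longrightarrow D(k)_{\geq0}
\]
be a functor which preserves finite sums in each variable. Then $M(V)=L(V,\dots,V)$ is a functor on $\cA^\simeq$. The inclusion $V\to V\oplus V'$ in the covariant variables and the projection $V\oplus V'\to V$ in the contravariant variables give a natural map
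\begin{equation}\label{incl}
M(V)\longrightarrow M(V\oplus V').
\end{equation}
For $V'=T$, this makes $M$ a coefficient system. We call it a \emph{tensor system of type} $(p,q)$.

\begin{lem}\label{coinv}
Let $p>q$ and $m>p+q$. Then the coinvariants of $\GL_m(\Z)$ on $\Lambda=(\Z^m)^{\otimes p}\otimes((\Z^m)^*)^{\otimes q}$ vanish.
\end{lem}

\begin{proof}
Let $(e_i)$ and $(f_i)$ be the standard dual bases, and let
\[
x=e_{i_1}\otimes\dots\otimes e_{i_p}\otimes f_{j_1}\otimes\dots\otimes f_{j_q}
\]
be a basis tensor. Choose an index $n$ which does not occur in $x$. Given a factor $e_i$ of $x$, let $x'$ be the tensor obtained by replacing this one factor by $e_n$. Let $g$ be the elementary matrix with $ge_n=e_n+e_i$. It satisfies $gf_i=f_i-f_n$ and fixes the other vectors of both bases.

If $f_i$ does not occur in $x$, then $gx'=x'+x$, so $x$ vanishes in the coinvariants. By symmetry, so does any basis tensor in which some $f_i$ occurs but $e_i$ does not.

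Suppose that $e_i$ occurs at least twice in $x$. Then $gx'-x'-x$ is a linear combination of basis tensors which contain $f_n$. Those which do not contain $e_n$ vanish in the coinvariants. The others have more distinct covariant indices than $x$. By induction, we may therefore assume that $i_1,\dots,i_p$ are distinct. Since $p>q$, one of them is not among $j_1,\dots,j_q$, and the previous paragraph applies.
\end{proof}

\begin{prop}\label{vanishing}
If $M$ is a tensor system of type $(p,q)$ with $p>q$, then $\Cst(\cA;M)\simeq0$.
\end{prop}

\begin{proof}
Let $H$ be the homology of $\colim_{\cA^\simeq}M$. The maps \eqref{incl} make $H$ a module over the graded commutative ring $B=H_*(\cA^\simeq;k)$, and $\sigma$ is multiplication by $[T]\in B_0$. We have to show that $H[\sigma^{-1}]=0$. Every class $[V]\in B_0$ divides a power of $[T]$, so it acts invertibly on $H[\sigma^{-1}]$.

Let $m>p+q$, and let $\delta\colon\cA^\simeq\to\cA^\simeq$ be the functor $V\mapsto V^{\oplus m}$. By multiadditivity, $M\circ\delta$ is a sum of copies of $M$ indexed by the basis tensors of $\Lambda$. Hence the canonical map $\colim(M\circ\delta)\to\colim M$ induces a homomorphism
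\[
\Phi\colon H\otimes\Lambda\longrightarrow H.
\]
A matrix $g\in\GL_m(\Z)=\pi_0\Aut(\Sph^{\oplus m})$ gives a natural automorphism of $\delta$, and so an automorphism of $\colim(M\circ\delta)$ over $\colim M$. By multiadditivity, it acts on $H\otimes\Lambda$ as $\id\otimes g$. So $\Phi$ factors through the coinvariants, and $\Phi=0$ by Lemma \ref{coinv}.

Now assume that $H[\sigma^{-1}]$ vanishes in degrees less than $i$, as it does for $i=0$. Let $x\in H_i$ be supported on the component of an object $V_0$. The class $\Phi(x\otimes e_1^{\otimes p}\otimes f_1^{\otimes q})$ is the image of $x$ under the composite
\[
H\longrightarrow H\otimes_k B\longrightarrow H,
\]
where the first map is induced by $V\mapsto(V,V^{\oplus m-1})$ and the second is the module structure. The first map sends $x$ to $x\otimes[V_0^{\oplus m-1}]+\sum x'\otimes y'$, with all $x'$ of degree less than $i$. The classes $x'$ vanish in $H[\sigma^{-1}]$. It follows that $x\cdot[V_0^{\oplus m-1}]$ vanishes there, and hence so does $x$. This completes the induction.
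\end{proof}

\subsection{Positive systems}

\begin{defn}
The class of \emph{positive} coefficient systems on $\cA$ is the smallest class such that:
\begin{enumerate}
\item it contains the tensor systems of type $(p,q)$ with $p>q$;
\item it is closed under colimits and extensions;
\item it contains $M$ if, for every $N$, there is an $N$-connected map from $M$ to a system in the class.
\end{enumerate}
\end{defn}

\begin{lem}\label{positive}
Let $M$ and $M'$ be positive systems on $\cA$.
\begin{itemize}
\item[(a)] We have $\Cst(\cA;M)\simeq0$.
\item[(b)] The system $M\otimes M'$ is positive.
\item[(c)] Let $j\geq2$. Let $L$ be a functor from $\cA\op\times\cA^j$ to connective spectra which is additive in each variable and symmetric in the last $j$ variables. Put $E(V)=L(V;V,\dots,V)_{h\Sigma_j}$, with structure maps as in \eqref{incl}. Then
\[
V\longmapsto\Sigma^{-1}\widetilde C_*(\Omega^\infty\Sigma E(V);k)
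\]
is a positive system.
\end{itemize}
\end{lem}

\begin{proof}
(a) The systems with $\Cst(\cA;M)\simeq 0$ satisfy (ii) and (iii), and they satisfy (i) by Proposition \ref{vanishing}.

(b) Types add under tensor products. Tensoring with a fixed system preserves colimits, extensions and $N$-connected maps. The claim follows, first when $M'$ is one of the systems in (i), and then in general.

(c) We use the Goodwillie tower $(Q_m)_{m\geq0}$ of the functor $\Sigma^\infty\Omega^\infty$ on spectra (see \cite{AK}). Here $Q_0=0$, and the fibre of $Q_m(Z)\to Q_{m-1}(Z)$ is $(Z^{\otimes m})_{h\Sigma_m}$. If $Z$ is $1$-connective, then $\Sigma^\infty\Omega^\infty Z\to Q_m(Z)$ is $m$-connected.

Take $Z=\Sigma E(V)$ and apply $\Sigma^{-1}k\otimes-$. By naturality, we obtain a tower of coefficient systems. Its $m$-th layer consists of the homotopy orbits of $\Sigma_j\wr\Sigma_m$ acting on
\[
V\longmapsto\Sigma^{-1}k\otimes\big(\Sigma L(V;V,\dots,V)\big)^{\otimes m}.
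\]
This is a tensor system of type $(jm,m)$, and $jm>m$. So all stages of the tower are positive by (i) and (ii), and (iii) finishes the proof.
\end{proof}

\section{Comparison with the stabilization}\label{sec-comparison}

\subsection{Recollections}
Let $\cC$ be a pointed compactly generated $\infty$-category, with stabilization $\Sigma^\infty\colon\cC\to\Sp(\cC)$. We write $\hom$ for the mapping spectra of $\Sp(\cC)$, and $P_j$ for the $j$-excisive approximation of the identity functor of $\cC$. Then $P_1=\Omega^\infty\Sigma^\infty$, and for $j\geq2$ there are natural fibre sequences
\begin{equation}\label{layers}
P_jW\longrightarrow P_{j-1}W\longrightarrow\Omega^\infty\Sigma\,\bD_j(\Sigma^\infty W),
\qquad \bD_j(V)=\bL_j(V,\dots,V)_{h\Sigma_j}.
\end{equation}
Here $\bL_j\colon\Sp(\cC)^j\to\Sp(\cC)$ is symmetric and exact in each variable, and it is determined by the homogeneous functor $\Omega^\infty\bD_j\Sigma^\infty$. See \cite{Go} and \cite[Section 6.1]{Lu}. In particular, if $\Sigma^\infty f$ is an equivalence, then so is $P_jf$ for every $j$.

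Heuts \cite{He} realizes the functors $P_j$ by a tower
\[
\cC\longrightarrow\cdots\longrightarrow P_j\cC\longrightarrow P_{j-1}\cC\longrightarrow\cdots\longrightarrow P_1\cC
\]
of pointed compactly generated $\infty$-categories and left adjoint functors. We need the following properties of this tower, in which $\cD$ stands for $\cC$ or for any $P_l\cC$ with $l\geq j$.
\begin{itemize}
\item[(1)] The identity functor of $P_j\cC$ is $j$-excisive.
\item[(2)] The unit of the adjunction $\cD\rightleftarrows P_j\cC$ is the $j$-excisive approximation of $\id_{\cD}$.
\item[(3)] The functor $\cD\to P_1\cC$ is the stabilization of $\cD$.
\end{itemize}
We denote all the functors in (3) by $\Sigma^\infty$.

Let $q\colon P_j\cC\to P_{j-1}\cC$ be the functor in the tower, and let $u$ be its right adjoint. Applying \eqref{layers} to $P_j\cC$, we obtain a fibre sequence
\begin{equation}\label{toplayer}
W\longrightarrow uqW\xrightarrow{\ \kappa_W\ }\Omega^\infty\Sigma\,\bD_j(\Sigma^\infty W),
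\end{equation}
natural in $W\in P_j\cC$. The functor $\bD_j$ here is the same as for $\cC$, because the adjunction $\cC\rightleftarrows P_j\cC$ carries the first map of \eqref{toplayer} to the first map of \eqref{layers}. By (1) and (3), the functor $\Sigma^\infty$ is conservative on $P_j\cC$. Hence $q$ is conservative too.

\subsection{Convergent theories}
Let $\cT\subset\cC$ be a full subcategory of compact objects which is closed under finite coproducts and is a theory. Let $\cT_j\subset P_j\cC$ be the full subcategory spanned by the images of the objects of $\cT$. Each $\cT_j$ is a theory, and we call the additive theory $\cA=\cT_1\subset\Sp(\cC)$ the \emph{stabilization} of $\cT$. By (2), the space of maps in $\cT_j$ between the images of $W$ and $W'$ is $\Map_\cC(W,P_jW')$.

\begin{defn}\label{def-convergent}
The theory $\cT\subset\cC$ is \emph{convergent} if the following conditions hold.
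\begin{enumerate}
\item There are integers $a_j\geq0$, for $j\geq2$, with $a_j\to\infty$, such that the spectrum $\hom(V_0,\bL_j(V_1,\dots,V_j))$ is $a_j$-connective for all $V_0,\dots,V_j\in\cA$.
\item For all $W,W'\in\cT$, the map $\Map(W,W')\to\lim_j\Map(W,P_jW')$ is an equivalence.
\end{enumerate}
\end{defn}

Assume from now on that $\cT$ is convergent. The objects of $\cA$ are compact, so $\hom(V,-)$ commutes with homotopy orbits for $V\in\cA$. Thus $\hom(V,\bD_jV')$ is $a_j$-connective for $V,V'\in\cA$, and
\[
E_j(V)=\hom(V,\bD_jV)
\]
has the form considered in Lemma \ref{positive}(c).

\begin{lem}\label{limit}
The connectivity of $\cT^\simeq\to\cT_j^\simeq$ tends to infinity with $j$.
\end{lem}

\begin{proof}
By \eqref{layers}, the map $\Map(W,P_iW')\to\Map(W,P_{i-1}W')$ is $a_i$-connected for $W,W'\in\cT$. By (ii), the functor $\cT\to\cT_j$ is therefore $a$-connected on mapping spaces, where $a=\min_{i>j}a_i$. It is essentially surjective by definition. If a map $f$ in $\cT$ becomes invertible in $\cT_j$, then $\Sigma^\infty f$ and all the $P_if$ are invertible. Then $f$ is invertible by (ii) and the Yoneda lemma. So the map of maximal subgroupoids is $(a+1)$-connected.
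\end{proof}

Fix $j\geq2$. For $W\in\cT_j$, let $F(W)$ be the fibre of $q\colon\cT_j^\simeq\to\cT_{j-1}^\simeq$ over $qW$. Its points are pairs $(W',\varphi\colon qW\simeq qW')$, and it is based at $(W,\id)$. Adding $T$ gives a natural based map $F(W)\to F(sW)$.

\begin{lem}\label{fibre}
There is an equivalence of based spaces
\[
o\colon F(W)\xrightarrow{\ \simeq\ }\Omega^\infty\Sigma E_j(\Sigma^\infty W)
\]
which is natural in $W\in\cT_j^\simeq$ and compatible with the structure maps for $s$.
\end{lem}

\begin{proof}
An equivalence $\varphi\colon qW\simeq qW'$ has an adjoint $\varphi^\flat\colon W\to uqW'$. It also induces an equivalence $\Sigma^\infty W\simeq\Sigma^\infty W'$. We define $o(W',\varphi)$ to be the composite
\[
W\xrightarrow{\ \varphi^\flat\ }uqW'\xrightarrow{\ \kappa_{W'}\ }\Omega^\infty\Sigma\,\bD_j(\Sigma^\infty W')\simeq\Omega^\infty\Sigma\,\bD_j(\Sigma^\infty W).
\]
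This is a point of $\Omega^\infty\Sigma E_j(\Sigma^\infty W)$, and it is natural in the triple $(W,W',\varphi)$. By \eqref{toplayer}, the space of nullhomotopies of $o(W',\varphi)$ is the space of lifts of $\varphi$ to a map $W\to W'$. In particular, the lift $\id_W$ makes $o$ a based map.

It also follows that the fibre of $o$ over the base point is the space of pairs $(W',f\colon W\to W')$ such that $qf$ is invertible. Since $q$ is conservative, this is the space of equivalences with source $W$, which is contractible. The target of $o$ is connected because $a_j\geq0$. Hence $o$ is an equivalence.

Finally, consider the map $o(W'\sqcup T,\varphi\sqcup\id)$, whose source is $W\sqcup T$. By the naturality of $\kappa$ for $W'\to W'\sqcup T$, its restriction to $W$ is $o(W',\varphi)$ followed by the map induced by $W\to W\sqcup T$. Its restriction to $T$ has the nullhomotopy given by the lift $T\to W'\sqcup T$. These identifications are natural in $(W,W',\varphi)$. At the base point they agree with the nullhomotopy given by $\id_{W\sqcup T}$. They identify $o(W'\sqcup T,\varphi\sqcup\id)$ with the image of $o(W',\varphi)$ under the structure map of $E_j$, as required.
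\end{proof}

\subsection{The comparison map}

\begin{thm}\label{main}
Let $\cT$ be a convergent theory with stabilization $\cA$. Then
\[
\Sigma^\infty\colon\Ks(\cT)\longrightarrow\Ks(\cA)
\]
is an equivalence of infinite loop spaces.
\end{thm}

\begin{proof}
Fix a prime field $k$. We prove the following by induction on $j$: the complex $\Cst(\cT_j;M)$ vanishes for every positive system $M$ on $\cA$, and $\Cst(\cT_j;k)\to\Cst(\cA;k)$ is an equivalence. The case $j=1$ is Lemma \ref{positive}(a).

Let $j\geq2$, and let $M$ be either a positive system or the constant system $k$. Let $Y_\bullet$ be the \v Cech nerve of $q\colon\cT_j^\simeq\to\cT_{j-1}^\simeq$. Thus $Y_m$ is the fibre product of $m+1$ copies of $\cT_j^\simeq$ over $\cT_{j-1}^\simeq$. Since $q$ is surjective on components, we have $|Y_\bullet|\simeq\cT_{j-1}^\simeq$. The endomorphism $s$ acts on $Y_\bullet$. Let $G_m(M)$ be the telescope of the induced endomorphism of $\colim_{Y_m}M$. Then $G_\bullet(M)$ is a simplicial object with
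\[
G_0(M)=\Cst(\cT_j;M),\qquad |G_\bullet(M)|\simeq\Cst(\cT_{j-1};M).
\]
Let $\overline G_\bullet(M)$ be the cofibre of the degeneracy map from the constant simplicial object on $G_0(M)$ to $G_\bullet(M)$. Then $\overline G_0(M)=0$, and there is a cofibre sequence
\begin{equation}\label{cech}
\Cst(\cT_j;M)\longrightarrow\Cst(\cT_{j-1};M)\longrightarrow|\overline G_\bullet(M)|.
\end{equation}

The projection $Y_m\to\cT_j^\simeq$ to the first factor has fibre $F(W)^m$ over $W$. The degeneracy is the section given by the base points. By Lemmas \ref{fibre} and \ref{positive}(c), there is a positive system $\Theta$ on $\cA$ such that $C_*(F(-);k)\simeq k\oplus\Sigma\Theta$ as coefficient systems on $\cT_j$. Therefore
\[
G_m(M)\simeq\Cst\big(\cT_j;M\otimes(k\oplus\Sigma\Theta)^{\otimes m}\big),
\]
and the degeneracy is the inclusion of the summand which does not involve $\Theta$. By Lemma \ref{positive}(b), it follows that
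\begin{equation}\label{terms}
\overline G_m(M)\simeq\Sigma\,\Cst(\cT_j;M_m)\quad\text{for some positive system }M_m.
\end{equation}

Suppose that $\Cst(\cT_j;M')$ is $t$-connective for all positive systems $M'$. This is true for $t=0$. By \eqref{terms}, every $\overline G_m(M)$ is $(t+1)$-connective. Since $\overline G_0(M)=0$, the realization $|\overline G_\bullet(M)|$ is $(t+2)$-connective. If $M$ is positive, then the middle term of \eqref{cech} vanishes by the induction on $j$, so $\Cst(\cT_j;M)$ is $(t+1)$-connective. By induction on $t$, we conclude that $\Cst(\cT_j;M)\simeq0$ for all positive $M$.

Now take $M=k$. Then $\overline G_\bullet(k)\simeq0$ by \eqref{terms}, so the first map in \eqref{cech} is an equivalence. This completes the induction on $j$.

By Lemma \ref{limit}, the map $\Cst(\cT;k)\to\Cst(\cA;k)$ is an equivalence. As $k$ was an arbitrary prime field, $\Ks(\cT)\to\Ks(\cA)$ is an integral homology equivalence. It is a map of infinite loop spaces, so it is an equivalence.
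\end{proof}

\begin{cor}\label{main2}
Suppose that the finite coproducts of copies of a compact object $T\in\cC$ form a convergent theory, and let $R=\hom(\Sigma^\infty T,\Sigma^\infty T)$. Then $B\Aut(T^{\sqcup\infty})^+\to B\GL_\infty(R)^+$ is an equivalence. \qed
\end{cor}

\begin{rem}
Connectivity of the layers alone is not sufficient. For the circle in the $\infty$-category of pointed spaces, the spectra in Definition \ref{def-convergent}(i) are connective. But by \cite{Ga} the comparison map is the unit $QS^0\to A(*)$, which is not an equivalence.
\end{rem}

\section{Example: Cobordism categories of bounded dimension}\label{sec-spaces}

\subsection{Spherical objects}
Let $X$ be a connected CW complex with a base point and fundamental group $\pi$. Let $\cR^{hf}(X)$ be the Waldhausen category of homotopy finite retractive spaces over $X$, so that $A(X)=K(\cR^{hf}(X))$. Passing to the homotopy fibres of the retractions, we regard retractive spaces as objects of $\cC=\Fun(X,\cS_*)$, where $\cS_*$ is the $\infty$-category of pointed spaces. We call a retractive space \emph{$a$-connected} if these fibres are $a$-connected. As usual, $|wS_m\cR^{hf}(X)|$ is the space of diagrams $E_1\to\dots\to E_m$ of finite objects in $\cC$.

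Let $n\geq2$. Following \cite[1.7]{Wa}, let $\cR^n(X)\subset\cR^{hf}(X)$ consist of the objects which are weakly equivalent to $X\vee\bigvee^rS^n$ for some $r$. Its cofibrations are the cofibrations with cofibre in $\cR^n(X)$. We write $\hAut_X$ for the space of automorphisms in $\cC$.

If $E$ is $(n-1)$-connected, then $\pi_n(E,X)\cong H_n(E,X;\Z\pi)$ by the Hurewicz theorem. So $E$ lies in $\cR^n(X)$ if and only if $H_*(E,X;\Z\pi)$ is a finitely generated free module concentrated in degree $n$. By lifting a basis, we also see that every cofibration in $\cR^n(X)$ is equivalent to the inclusion of a coproduct summand.

\begin{prop}\label{suspension}
For $n\geq2$ and $m\geq 0$, the suspension
\[
|wS_m\cR^n(X)|\longrightarrow|wS_m\cR^{n+1}(X)|
\]
becomes an equivalence after group completion with respect to the coproduct.
\end{prop}

\begin{proof}
We may assume that $m\geq 1$. For $1\leq i\leq m$, let $T_i\in\Fun(\{1<\dots<m\},\cC)$ be the diagram which is zero before the $i$-th place and constant at $X\vee S^n$ from there on. It corepresents the functor which sends $E_\bullet$ to the $n$-fold loop space of the fibre of $E_i$ over the base point, so it is compact. Let $\cT$ be the theory of finite coproducts of the $T_i$, with $T=T_1\sqcup\dots\sqcup T_m$. By the remarks above, $\cT^\simeq\simeq|wS_m\cR^n(X)|$.

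We claim that $\cT$ is convergent. In a diagram category the Goodwillie tower of the identity is formed objectwise. In $\cS_*$, it converges on simply connected spaces \cite{Go}, which gives condition (ii). Moreover,
\[
\bL_j(V_1,\dots,V_j)=\partial_j\otimes V_1\otimes\dots\otimes V_j,
\]
where $\partial_j$ is a wedge of spheres of dimension $1-j$ \cite{Jo}. Hence condition (i) holds with $a_j=(1-j)+nj-n=(n-1)(j-1)$.

The same applies with $n+1$ in place of $n$. Suspension is an equivalence between the stabilizations of the two theories, so the result follows from Theorem \ref{main}.
\end{proof}

We will use the following observation twice. A simplicial $E_\infty$-monoid with a contractible space of $0$-simplices has connected realization. Since group completion commutes with realization, this realization is unchanged by degreewise group completion.

\subsection{Complexes of dimension at most $n$}
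Say that a cofibration $E\rightarrowtail E'$ in $\cR^{hf}(X)$ has \emph{dimension at most $n$} if $E'$ is weakly equivalent, relative to $E$, to an object obtained from $E$ by attaching finitely many cells of dimension at most $n$. Let $\cR^{\leq n}(X)$ be the full subcategory of those $E$ for which $X\rightarrowtail E$ has dimension at most $n$. With the cofibrations of dimension at most $n$, it is a Waldhausen category.

The next proof adapts Quillen's resolution theorem \cite{Qu1}; compare also \cite{St}.

\begin{prop}\label{resolution}
For $n\geq2$, the map $K(\cR^n(X))\to K(\cR^{\leq n}(X))$ is an equivalence.
\end{prop}

\begin{proof}
For $0\leq a\leq n$, let $\cM_a\subset\cR^{\leq n}(X)$ be the Waldhausen subcategory of $(a-1)$-connected objects. It is closed under extensions, and $\cM_0=\cR^{\leq n}(X)$.

For $E\in\cM_n$, the homology $H_*(E,X;\Z\pi)$ is concentrated in degree $n$, where it is finitely generated and stably free. So every object of $S_m\cM_n$ lies in $S_m\cR^n(X)$ after adding suitably many of the objects $T_i$. Also, $|wS_m\cR^n(X)|$ is a union of components of $|wS_m\cM_n|$. Hence these two monoids have the same group completion, and $K(\cR^n(X))\simeq K(\cM_n)$ by the observation above.

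It remains to show that $K(\cM_{a+1})\to K(\cM_a)$ is an equivalence for $a<n$. By \cite[1.5.7]{Wa}, there is a fibre sequence
\[
|wS_\bullet\cM_{a+1}|\longrightarrow|wS_\bullet\cM_a|\longrightarrow|wS_\bullet S_\bullet(\cM_{a+1}\to\cM_a)|.
\]
So it suffices to prove that $|wS_\bullet(S_m\cM_{a+1}\to S_m\cM_a)|$ is contractible for each $m$. This is the classifying space of the subcategory $\cQ\subset\Fun(\{1<\dots<m\},\cC)$ whose objects are those of $S_m\cM_a$, and whose morphisms are the maps equivalent to cofibrations in $S_m\cM_a$ with cofibre in $S_m\cM_{a+1}$. The full subcategory $\cQ'\subset\cQ$ on the objects of $S_m\cM_{a+1}$ has the zero diagram as an initial object. By Quillen's Theorem A, it is enough to show that the comma category $E/\cQ'$ is weakly contractible for each $E\in\cQ$.

First we show that it is non-empty. A finite $(a-1)$-connected object $Z$ can be made $a$-connected by attaching finitely many $(a+1)$-cells. For $a=0$, this holds because $Z$ has finitely many components. For $a=1$, the kernel of $\pi_1Z\to\pi$ is normally generated by finitely many elements. For $a\geq2$, the module $\pi_a(Z,X)$ is the lowest homology of a finite free complex, so it is finitely generated. Now put $E_0=E^0_0=X$, and inductively let $E^0_i$ be obtained in this way from $E^0_{i-1}\cup_{E_{i-1}}E_i$. Since $a+1\leq n$, the map $E\to E^0$ is an object of $E/\cQ'$.

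For any object $E\to E'$ of $E/\cQ'$, the two maps
\[
E'\longrightarrow E'\cup_EE^0\longleftarrow E^0
\]
are cofibrations with cofibres $E^0/E$ and $E'/E$. They are therefore morphisms of $E/\cQ'$, and they are natural in $E'$. So the identity functor of $E/\cQ'$ is homotopic to a constant functor.
\end{proof}

\subsection{Models for $A$-theory}
The cobordism category $\cob(\cM,w)$ of a Waldhausen category $\cM$ is the simplicial space of strings of cospans $E_0\rightarrowtail E_{01}\leftarrow E_1$, composed by pushout. By \cite[Theorem 3.1]{RS}, there is a natural equivalence $\Omega\mathsf B\cob(\cM,w)\simeq K(\cM)$.

\begin{thm}\label{spheres}
For every connected $X$ and every $n\geq2$, the canonical maps
\begin{multline*}
\Z\times B\hAut_X\Big(X\vee\bigvee\nolimits^\infty S^n\Big)^+\longrightarrow\Omega\mathsf B\cob(\cR^n(X),w)\\
\longrightarrow\Omega\mathsf B\cob(\cR^{\leq n}(X),w)\longrightarrow A(X)
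\end{multline*}
are weak homotopy equivalences.
\end{thm}

\begin{proof}
The first space is the group completion $\Ks(\cR^n(X))$ of $|w\cR^n(X)|$. Consider the maps
\[
\Ks(\cR^n(X))\longrightarrow K(\cR^n(X))\longrightarrow A(X).
\]
Waldhausen proved that both become equivalences in the colimit over $n$ along suspension, and that suspension is a self-equivalence of $A(X)$ \cite[1.6.2, 1.7.1, 1.8.1, 2.2.1]{Wa}. By Proposition \ref{suspension} with $m=1$, suspension is an equivalence on the first term for $n\geq2$. By the same proposition for all $m$, and the observation following it, suspension is also an equivalence on the second term. So both maps are equivalences for each $n\geq2$. Proposition \ref{resolution} completes the proof.
\end{proof}

\section{Example: Nilpotent groups and $A$-theory}\label{sec-groups}

\subsection{Polynomial varieties}
Let $\cV$ be a variety of algebras, in the sense of universal algebra, whose operations include a group structure and in which the one-element algebra is initial. Let $T$ be the free algebra on one generator, and let $\cT$ be the category of finitely generated free algebras. The $\infty$-category $\cC$ of simplicial algebras is obtained from $\cT$ by freely adjoining sifted colimits. It is pointed and compactly generated.

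Let $U=\Map(T,-)\colon\cC\to\cS_*$ be the forgetful functor. The connective ring spectrum
\[
R_\cV=\hom(\Sigma^\infty T,\Sigma^\infty T)
\]
was introduced by Schwede \cite{Sc}. Its underlying spectrum is formed by the spaces $U(\Sigma^mT)$, that is, by the free algebras on the pointed simplicial sets $S^m$.

A reduced functor $\Psi$ from $\cT$ or $\cC$ to an additive category has natural splittings
\[
\Psi(W_1\sqcup\dots\sqcup W_l)\simeq\bigoplus_{\varnothing\neq S\subset\{1,\dots,l\}}\cross_{|S|}\Psi\big((W_i)_{i\in S}\big)
\]
into cross effects. It has \emph{degree at most $N$} if $\cross_l\Psi=0$ for $l>N$.

\begin{defn}
The variety $\cV$ is \emph{polynomial} if the underlying group functor on $\cT$ has a finite natural central series $U=U_1\supset\dots\supset U_{c+1}=1$ whose quotients $\Psi_i=U_i/U_{i+1}$ have finite degree.
\end{defn}

\begin{exa}\label{examples}
Every variety of nilpotent groups of bounded class is polynomial. Indeed, $W\mapsto W^{\mathrm{ab}}$ preserves coproducts, and the $i$-th lower central quotient of $W$ is a natural quotient of $(W^{\mathrm{ab}})^{\otimes i}$. The same argument applies to nilpotent groups of class at most $c$ with an action of a fixed group. Further examples are the commutative, associative or Lie algebras without unit in which all products of length $c+1$ vanish.
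\end{exa}

The links between nilpotence, degree and excision used in the next proof are familiar from \cite{BD, JM}.

\begin{thm}\label{varieties}
For a polynomial variety $\cV$, the theory $\cT$ is convergent. Hence
\[
B\Aut(T^{\sqcup\infty})^+\longrightarrow B\GL_\infty(R_\cV)^+
\]
is a weak homotopy equivalence.
\end{thm}

\begin{proof}
Let $N$ bound the degrees of the $\Psi_i$. Extend $U/U_i$ and $\Psi_i$ to functors on $\cC$ which preserve sifted colimits, with values in pointed spaces and connective spectra, respectively. The central extensions give natural fibre sequences
\begin{equation}\label{central}
U/U_{i+1}\longrightarrow U/U_i\longrightarrow\Omega^\infty\Sigma\Psi_i
\end{equation}
on $\cT$. They extend to $\cC$, because sifted colimits preserve fibre sequences with connected base. The cross effects of $\Psi=\Psi_i$ are connective and preserve sifted colimits in each variable. In particular, $\Psi$ has degree at most $N$ on $\cC$.

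We claim that $\Psi$ is $N$-excisive. A strongly cocartesian $(N+1)$-cube is determined by maps $W\to Z_l$ for $0\leq l\leq N$. Resolving each $Z_l$ by the bar construction under $W$ exhibits it as a realization of cubes of the form $S\mapsto W\sqcup\bigsqcup_{l\in S}W_l$. The total cofibre of $\Psi$ on such a cube is
\[
\cross_{N+1}\Psi(W_0,\dots,W_N)\oplus\cross_{N+2}\Psi(W,W_0,\dots,W_N)=0.
\]
This proves the claim. By \eqref{central}, the functor $U$ is $N$-excisive. It is conservative and preserves limits, so $\id_\cC$ is $N$-excisive as well. Thus condition (ii) of Definition \ref{def-convergent} holds, and $\bL_j=0$ for $j>N$.

It remains to show that $\hom(\Sigma^\infty T,\bL_j(\Sigma^\infty W_1,\dots,\Sigma^\infty W_j))$ is connective. Since $U$ preserves limits and filtered colimits, this is the multilinear functor which classifies the $j$-th layer of $U$. By \eqref{central}, it is a finite extension of the corresponding functors for the $\Psi_i$. By \cite{Go}, these are
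\[
\colim_m\ \Sigma^{-jm}\cross_j\Psi_i(\Sigma^mW_1,\dots,\Sigma^mW_j).
\]
Now $\Sigma W$ is the realization of a simplicial object which is zero in degree $0$. So if a reduced functor $G$ preserves realizations and has $t$-connective values, then $G\circ\Sigma$ has $(t+1)$-connective values. Applying this $m$ times in each variable shows that every term of the colimit is connective. The last assertion follows from Corollary \ref{main2}.
\end{proof}

\subsection{Free nilpotent groups}
Let $\pi$ be a group. Let $N^c_r(\pi)$ be the free nilpotent group of class $c$ on the $\pi$-set $\pi\times\{1,\dots,r\}$, and put
\[
G^c(\pi)=\colim_r\Aut_\pi(N^c_r(\pi)).
\]
Thus $G^1(\pi)=\GL_\infty(\Z\pi)$ and $G^c(1)=\Aut(N^c_\infty)$. Let $\Sph_c[\pi]$ be the ring spectrum $R_\cV$ of the variety of nilpotent groups of class at most $c$ with an action of $\pi$.

The variety of all groups with an action of $\pi$ has ring spectrum $\Sph[\pi]$, since simplicial groups model pointed connected spaces. The functors $W\mapsto W/\gamma_{c+1}W$, where $\gamma_\bullet$ is the lower central series, induce a tower of left adjoints between the $\infty$-categories of simplicial algebras. They therefore induce a tower of ring spectra
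\[
\Sph[\pi]\longrightarrow\cdots\longrightarrow\Sph_2[\pi]\longrightarrow\Sph_1[\pi]=\Z\pi,
\]
compatibly with the comparison maps of Theorem \ref{varieties}.

\begin{thm}\label{nilpotent}
For every group $\pi$ and every $c\geq1$, there is an equivalence
\[
BG^c(\pi)^+\simeq B\GL_\infty(\Sph_c[\pi])^+.
\]
The resulting map $A(B\pi)\to\Z\times BG^c(\pi)^+$ is $(1+\lceil\log_2(c+1)\rceil)$-connected. In particular,
\[
A(B\pi)\simeq\Z\times\holim_c\ BG^c(\pi)^+.
\]
\end{thm}

\begin{proof}
The first statement is Theorem \ref{varieties}, applied to Example \ref{examples}. Put $\ell=\lceil\log_2(c+1)\rceil\geq1$. Curtis's connectivity theorem \cite{Cu} states that if $W$ is a $t$-connected free simplicial group, with $t\geq0$, then $\gamma_{c+1}W$ is $(t+\ell)$-connected.

We apply it to the free group $W$ on the pointed simplicial set $\pi_+\wedge S^m$, which is $(m-1)$-connected. Then $W\to W/\gamma_{c+1}W$ is $(m+\ell)$-connected, so $\Sph[\pi]\to\Sph_c[\pi]$ is $\ell$-connected. The induced map on $B\GL_\infty$ is therefore $(\ell+1)$-connected, and it remains so after the plus construction. Finally, $A(B\pi)\simeq\Z\times B\GL_\infty(\Sph[\pi])^+$ by \cite[2.2.1]{Wa}.
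\end{proof}

For instance, $\pi_3B\Aut(N^c_\infty)^+\cong\pi_3A(*)\cong\Z/24\oplus\Z/2$ for all $c\geq4$, by the calculation in \cite{BW}. For free groups the corresponding group is $\Z/24$, and for free abelian groups it is $\Z/48$.

\begin{cor}\label{hcob}
Let $F_r$ be the free group of rank $r$, and let $\mathcal H(*)$ be the stable space of smooth $h$-cobordisms on a disc. There is a homotopy fibre sequence
\[
\mathcal H(*)\longrightarrow B\Aut(F_\infty)^+\longrightarrow\holim_c\ B\Aut(N^c_\infty)^+ .
\]
\end{cor}

\begin{proof}
By Theorem \ref{nilpotent} and naturality, the second map is identified with the comparison map $B\Aut(F_\infty)^+\to B\GL_\infty(\Sph)^+$. The map $B\Sigma_\infty^+\to B\Aut(F_\infty)^+$ is an equivalence by \cite{Ga}. The composite of the two is the restriction of the unit $QS^0\to A(*)$ to the unit components. The unit is bijective on components, and its homotopy fibre is $\mathcal H(*)$ by \cite{WJR}.
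\end{proof}

\begin{rem}
Multiplication by $i$ on the $i$-th Lie power factors through the $i$-th tensor power, whose linearization vanishes for $i\geq2$. So $\Sph_c[1]\to\Z$ is an equivalence after inverting $c!$. Hence $\Aut(N^c_\infty)\to\GL_\infty(\Z)$ is an isomorphism on homology with coefficients in $\Z[1/c!]$. Rationally, this recovers the theorem of \cite{Sz2}.
\end{rem}

\subsection{Finite $p$-groups}
Let $p$ be a prime. The lower $p$-central series of a group $W$ is defined by $\lambda_1W=W$ and $\lambda_{c+1}W=(\lambda_cW)^p[W,\lambda_cW]$. The groups $P^c_r=F_r/\lambda_{c+1}F_r$ are finite $p$-groups, and they are the free groups of a nilpotent variety. We write $\mathbb{CP}^\infty_{-1}$ for the Thom spectrum of the negative of the tautological line bundle over $\mathbb{CP}^\infty$.

\begin{thm}\label{pgroups}
There is an equivalence
\[
\holim_c\ \big(B\Aut(P^c_\infty)^+\big)^\wedge_p\simeq\Omega^\infty_0\big(\Sph\vee\Sigma\mathbb{CP}^\infty_{-1}\big)^\wedge_p .
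\]
\end{thm}

\begin{proof}
Let $R_c$ be the ring spectrum of the variety in question, so that $\pi_0R_c=\Z/p^c$. By Theorem \ref{varieties}, we have $B\Aut(P^c_\infty)^+\simeq\Omega^\infty_0K(R_c)$. We apply the Dundas--Goodwillie--McCarthy theorem to $R_c\to\mathbb F_p$ and use that $K(\mathbb F_p)^\wedge_p$ is the connective cover of $TC(\mathbb F_p)^\wedge_p$ (see \cite{DGM}). This identifies $K(R_c)^\wedge_p$ with the connective cover of $TC(R_c)^\wedge_p$.

The groups $K_1(R_c)$ are finite, so the homotopy limit in the statement is connected. Moreover, $TC(\Sph)^\wedge_p\simeq(\Sph\vee\Sigma\mathbb{CP}^\infty_{-1})^\wedge_p$ by \cite{BHM}. It remains to show that $TC(\Sph)/p\to\lim_cTC(R_c)/p$ is an equivalence.

Let $W$ be the free group on the pointed simplicial set $S^m$. By the Freudenthal theorem for $\Gamma$-spaces \cite{Ly}, we have $\pi_iR_c=\pi_{i+m}(W/\lambda_{c+1}W)$ once $m$ is large in terms of $i$ alone. These groups are finite. By \cite[Chapter IV]{BK}, the degreewise pro-$p$ completion of $W$ is a model for $\Omega(S^{m+1})^\wedge_p$. Hence $\Sph\to\lim_cR_c$ is the $p$-completion.

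Call a tower of connective spectra \emph{null} if each of its towers of homotopy groups is pro-trivial. The cofibres of the maps $\Sph/p\to R_c/p$ have finite homotopy groups and trivial limit, so they form a null tower. Null towers are closed under extensions, realizations, and tensor products with towers of connective spectra. The cyclic bar construction then shows that the cofibres of $\Sph/p\to THH(R_c)/p$ form a null tower. Thus $THH(\Sph)/p\simeq\lim_cTHH(R_c)/p$.

Homotopy fixed points and homotopy orbits for the circle both commute with limits of towers of connective spectra. Modulo $p$, the spectrum $TC$ is the fibre of a natural map $THH^{hS^1}\to THH^{tS^1}$ \cite{NS}. So the same equivalence holds for $TC$.
\end{proof}

\begin{rem}
In Theorems \ref{nilpotent} and \ref{pgroups}, the rank tends to infinity before the class does. We make no assertion about the opposite order, which would concern the automorphism groups of free pro-nilpotent or pro-$p$ groups of finite rank.
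\end{rem}

\end{document}
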